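# Symbolic powers, wild ramification, and the Eisenbud–Mazur conjecture in height two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $I$ be a proper ideal in a regular local ring $(R,\mathfrak m)$ of any characteristic, and let $h\ge2$ bound the heights of its associated primes. We prove that
$$I^{(hn+kn+j)}\subseteq \mathfrak m^{j+1}\,(I^{(k+1)})^n\qquad(n\ge1,\ k,j\ge0).$$
This improves theorems of Hochster–Huneke, Takagi–Yoshida, Johnson and Murayama. For $h=2$ it proves the Eisenbud–Mazur conjecture in height two, and it is optimal for every $n,k,j$. We also extend the Grifo–Huneke containments over $\mathbb C$ to Du Bois and rational singularities.

## 1. Introduction

Let $I$ be a proper ideal of a regular ring $R$, and let $W$ be the complement of the union of its associated primes. Put $I^{(m)}=I^mR_W\cap R$. Let $\ell(I)$ be the largest analytic spread of $IR_P$, as $P$ runs over the associated primes of $I$. It is at most the largest height of such a prime.

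### Known results

Let $h\ge\ell(I)$, $n\ge1$ and $k_1,\dots,k_n\ge0$. By work of Ein–Lazarsfeld–Smith [ELS], Hochster–Huneke [HH02], Johnson [J], Ma–Schwede [MS] and Murayama [M],
$$I^{(hn+k_1+\dots+k_n)}\subseteq I^{(k_1+1)}\cdots I^{(k_n+1)}.\tag{1.1}$$
If $(R,\mathfrak m)$ is local, one more symbolic power gives one factor of $\mathfrak m$:
$$I^{(hn+k_1+\dots+k_n+1)}\subseteq \mathfrak m\, I^{(k_1+1)}\cdots I^{(k_n+1)}.\tag{1.2}$$
With all $k_i$ equal, (1.2) is part (1) of the Main Theorem of Takagi–Yoshida [TY], which extends [HH07]. Johnson [J] proved (1.2) in equal characteristic, and Murayama [M, Theorem C] proved it for all regular local rings.

These results were motivated by the conjecture of Eisenbud and Mazur [EM] that $I^{(2)}\subseteq\mathfrak mI$ for unmixed ideals in equal characteristic zero. That containment is known for special classes, such as radical perfect ideals of height two. In positive characteristic it fails in height three [EM]. For general ideals of height two, (1.2) gives only $I^{(3)}\subseteq\mathfrak mI$. Takagi and Yoshida conjectured that $I^{(2)}\subseteq \mathfrak mI$ if $I$ is unmixed of height two and $R/I$ is F-pure [TY, Conjecture 3.5].

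Part (2) of their Main Theorem states that $I^{(hn+kn-1)}\subseteq(I^{(k+1)})^n$ if $I$ has height at least two and $R/I$ is F-pure or of dense F-pure type. For $k=0$, Grifo and Huneke [GH] improved this to Harbourne's containment $I^{(hn-h+1)}\subseteq I^n$. They also proved $I^{((h-1)(n-1)+1)}\subseteq I^n$ when $R/I$ is strongly F-regular or log terminal.

The recent preprint [SH] announces that Harbourne's containment holds for $n\gg0$ for every radical ideal in a regular ring. It also announces a strengthened containment for homogeneous radical ideals in characteristic zero. In big height two this is the containment $I^{(2n)}\subseteq\mathfrak m^nI^n$ proposed by Harbourne and Huneke [HaH]. Our comparison with [SH] rests on its announced statements, as its full text was not available to us. We use none of its results.

### New results

**Theorem A.** *Let $(R,\mathfrak m)$ be any regular local ring, $I$ a proper ideal, and $h\ge\max\{2,\ell(I)\}$ an integer. For all $n\ge1$ and $j,k_1,\dots,k_n\ge0$,*
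$$I^{(hn+k_1+\dots+k_n+j)}\subseteq \mathfrak m^{\,j+1}\, I^{(k_1+1)}\cdots I^{(k_n+1)}.$$

The case $j=0$ gives the conclusion of (1.2) with the exponent of (1.1). The case $j=1$ replaces $\mathfrak m$ by $\mathfrak m^2$ in (1.2). Principal ideals show that $h\ge2$ is needed. Taking $n=1$ and $j=0$ gives the following.

**Corollary.** *In this setting $I^{(h)}\subseteq\mathfrak mI$. If all associated primes of $I$ have height at most two, then $I^{(m+1)}\subseteq\mathfrak mI^{(m)}$ for all $m\ge1$. In particular,*
$$I^{(2)}\subseteq\mathfrak mI .$$

Thus the Eisenbud–Mazur conjecture holds in height two, even in positive and mixed characteristic. The conjecture of Takagi and Yoshida follows, without the F-purity hypothesis.

The next theorem limits any further improvement. Write $\operatorname{ord}J=\max\{r: J\subseteq\mathfrak m^r\}$.

**Theorem B.** *For all $h\ge2$ and $m_0\ge1$ there is a radical ideal $I$ of pure height $h$, in the local ring of $\mathbb C^{h+1}$ at the origin, such that*
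$$\operatorname{ord}I^{(m)}=m+h-1\qquad(1\le m\le m_0).$$
*Consequently, if $I^{(N)}\subseteq\mathfrak m^{j+1}\prod_{i=1}^nI^{(k_i+1)}$ for all radical ideals of pure height $h$ in this ring, then*
$$N\ge hn+k_1+\dots+k_n+j-(h-2).$$

So for $h=2$, Theorem A is optimal for every choice of $n,j,k_1,\dots,k_n$. For all $h\ge2$ and $n\ge1$ there is an ideal of pure height $h$ with $I^{(hn)}\not\subseteq\mathfrak m^hI^n$. Hence the graded containments of [HaH] and [SH], in which the power of $\mathfrak m$ grows with $n$, do not extend to local rings.

Our last theorem weakens the hypotheses of Grifo and Huneke over $\mathbb C$.

**Theorem C.** *Let $\operatorname{Spec}R$ be a smooth affine complex variety. Let $I$ be a nonzero proper radical ideal whose minimal primes have height at most $h$, where $h\ge2$. Let $m,n\ge1$.*

1. *If $R/I$ is Du Bois, then $I^{(m+h)}\subseteq I\,I^{(m)}$. Hence $I^{(hn-h+1)}\subseteq I^n$.*
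2. *If $R/I$ has rational singularities, then $I^{(m+h-1)}\subseteq I\,I^{(m)}$. Hence $I^{((h-1)(n-1)+1)}\subseteq I^n$, and $I^{(n)}=I^n$ if $h=2$.*

Dense F-pure type implies Du Bois [S09], and log terminal implies rational. Both converses fail.

We do not settle the Eisenbud–Mazur conjecture in height at least three. We also do not improve part (2) of [TY] in positive characteristic or for $k>0$.

### Method

We start from the proof of (1.1) suggested by Hochster and Huneke and carried out in [M]. It takes roots of an element of a symbolic power, applies a Briançon–Skoda theorem in a big Cohen–Macaulay algebra, and uses flatness.

The new step is Proposition 3.2. In residue characteristic $p$, we write each root as a sum of $p$ conjugate elements to which the Briançon–Skoda theorem still applies. Conjugate elements have the same coefficients modulo the maximal ideal, so the coefficients of their sum vanish there.

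## 2. A reformulation

A bar denotes integral closure of ideals. We deduce Theorem A from a statement whose hypotheses are expressed by finitely many equations.

**Theorem 2.1.** *Let $(R,\mathfrak m)$ be a regular local ring, $\mathfrak a$ an ideal generated by $h\ge2$ elements, and $c\in R$. Put $J_k=(\mathfrak a^{k+1}:c^\infty)$. Let $n\ge1$, let $j,k_1,\dots,k_n\ge0$, and put $N=hn+\sum k_i+j$. If*
$$f\in\mathfrak m^N\quad\text{and}\quad cf\in\overline{\mathfrak a^N},$$
*then $f\in\mathfrak m^{j+1}J_{k_1}\cdots J_{k_n}$.*

*Proof of Theorem A from Theorem 2.1.* The faithfully flat extension $R\to R[t]_{\mathfrak mR[t]}$ commutes with symbolic powers and preserves $\ell(I)$ [HH02, Discussion 2.3]. So we may assume that $R/\mathfrak m$ is infinite. The residue field at every prime is then infinite.

Let $P_1,\dots,P_s$ be the maximal members of $\operatorname{Ass}(R/I)$. Each $IR_{P_i}$ has a reduction generated by $h$ elements. Whether given elements generate a reduction depends only on their classes modulo $P_iIR_{P_i}$. By the Chinese remainder theorem in $R_W$, and after clearing denominators, we find an ideal $\mathfrak a\subseteq I$ generated by $h$ elements such that $\mathfrak aR_W$ is a reduction of $IR_W$.

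Let $f\in I^{(N)}$. Then $f$ is integral over $\mathfrak a^NR_W$, so $cf\in\overline{\mathfrak a^N}$ for some $c\in W$. Also $f\in P_1^{(N)}\subseteq\mathfrak m^N$ by the Zariski–Nagata theorem [N, (38.3)]. Since $\mathfrak a\subseteq I$ and $c\in W$, we have $J_k\subseteq I^{(k+1)}$. Now apply Theorem 2.1. ∎

## 3. Proof of Theorem 2.1 in residue characteristic $p>0$

The theorem is trivial if $c=0$ or $\mathfrak a=0$, so assume both are nonzero.

There is a faithfully flat extension of $R$ which is a complete regular local ring, has algebraically closed residue field, and has maximal ideal generated by $\mathfrak m$. The ideals $J_k$ commute with flat extension. So we may assume that **$R$ is complete and $\kappa=R/\mathfrak m$ is algebraically closed**.

Let $K$ be the fraction field of $R$, and let $R^+$ be the integral closure of $R$ in an algebraic closure $\overline K$. Since $R$ is complete, $R^+$ is local. Denote its maximal ideal by $\mathfrak m^+$; its residue field is $\kappa$. Let $B$ be the $p$-adic completion of $R^+$, so that $B=R^+$ in characteristic $p$. We use the same letter for an element of $R^+$ and its image in $B$.

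We need three known theorems.

* **Flatness.** $B$ is a balanced big Cohen–Macaulay $R$-algebra, and hence is faithfully flat over the regular ring $R$. See [HH92] in characteristic $p$ and [B20, Corollary 5.17] in mixed characteristic.
* **Briançon–Skoda.** If $\mathfrak b\subseteq R$ is generated by $h$ elements, $k\ge0$, and $z\in R^+$ is integral over $\mathfrak b^{h+k}R^+$, then $z\in\mathfrak b^{k+1}B$. This is [HH95, Theorem 7.1] in characteristic $p$ and [RS, Corollary 5.1] in mixed characteristic. One applies these results to a finite extension of $R$ in $R^+$ containing $z$ and the coefficients of an equation of integral dependence.
* **Direct summand theorem.** A regular Noetherian ring is a direct summand, as a module, of every module-finite extension ring [H], [A].

We have $B/p^rB=R^+/p^rR^+$ for all $r$. Hence the residue map of $R^+$ extends to a map $\varepsilon:B\to\kappa$ with kernel $\mathfrak n=\mathfrak m^+B$. For $k\ge0$ put
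$$L_k=\{z\in R^+ : z\text{ is integral over }\mathfrak a^{h+k}R^+[1/c]\}.$$

**Lemma 3.1.** $L_k\subseteq J_kB$.

*Proof.* If $z\in L_k$, then $c^rz$ is integral over $\mathfrak a^{h+k}R^+$ for some $r$. Thus $c^rz\in\mathfrak a^{k+1}B$. By flatness, $z\in(\mathfrak a^{k+1}:c^r)B\subseteq J_kB$. ∎

**Proposition 3.2.** $L_k\cap\mathfrak m^+\subseteq J_k\,\mathfrak n$.

*Proof.* Let $0\ne u\in L_k\cap\mathfrak m^+$. Since $R$ is factorial, we can write $\mathfrak a=g\mathfrak b$, where $\mathfrak b$ is generated by $h$ elements and lies in no height one prime. Both $L_k$ and $J_k$ depend only on $\mathfrak aR[1/c]$. So we may delete from $g$ all prime factors that divide $c$, and assume that $g$ and $c$ are coprime.

*Case 1: $g\in\mathfrak m$.* Put $u'=u/g^{h+k}$. Divide an equation of integral dependence for $u$ by the appropriate power of $g$. This shows that $u'$ lies in $R^+[1/c]$ and is integral over $\mathfrak b^{h+k}R^+[1/c]$. Also $u'\in R^+[1/g]$. The minimal polynomial of $u'$ over $K$ therefore has coefficients in $R[1/c]\cap R[1/g]=R$, so $u'\in R^+$.

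Lemma 3.1, applied to $\mathfrak b$, now gives
$$u\in g^{h+k}(\mathfrak b^{k+1}:c^\infty)B\subseteq g^{h-1}J_kB\subseteq J_k\mathfrak n.$$
The last inclusion uses $h\ge2$.

*Case 2: $g$ is a unit.* By flatness, $J_kB\cong J_k\otimes_RB$. Define
$$\lambda=1\otimes\varepsilon:\ J_kB\longrightarrow J_k\otimes_R\kappa .$$
Its kernel is $J_k\mathfrak n$, so we must show that $\lambda(u)=0$.

Every $\sigma\in\operatorname{Aut}(\overline K/K)$ preserves $R^+$ and induces an $R$-algebra automorphism of $B$. It preserves $\mathfrak m^+$ and acts trivially on $R^+/\mathfrak m^+=R/\mathfrak m$. Thus $\varepsilon\sigma=\varepsilon$, and so
$$\lambda(\sigma z)=\lambda(z)\qquad\text{for all }z\in J_kB.\tag{3.1}$$

Let $S$ be the integral closure of $R$ in $K(u)$. It is a normal local domain, finite over $R$. As $u$ is a nonzero nonunit, it lies in a height one prime $\mathfrak q$ of $S$. By going down, $\mathfrak q\cap R$ has height one. Hence there is an element $x\in\mathfrak a\setminus\mathfrak q$. Choose $\varpi\in S$ generating the maximal ideal of the discrete valuation ring $S_{\mathfrak q}$, and consider
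$$\Phi(T)=T^p-u\,T^{p-1}+\varpi\,x^{p(h+k)}\in S[T].$$

This polynomial is Eisenstein over $S_{\mathfrak q}$, hence irreducible over $K(u)$. Its roots $z_1,\dots,z_p\in R^+$ are therefore conjugate over $K(u)$, and their sum is $u$.

The equation $\Phi(z_i)=0$ shows that $z_i$ is integral over the ideal $(u,x^{h+k})R^+$. Both generators of this ideal are integral over $\mathfrak a^{h+k}R^+[1/c]$. Hence $z_i\in L_k$, and $z_i\in J_kB$ by Lemma 3.1. By (3.1),
$$\lambda(u)=\lambda(z_1)+\dots+\lambda(z_p)=p\,\lambda(z_1)=0,$$
because $J_k\otimes_R\kappa$ is a vector space over a field of characteristic $p$. ∎

The next lemma lets us return from $R^+$ to $R$ without losing a power of $\mathfrak m$.

**Lemma 3.3.** *Let $S$ be a module-finite extension ring of $R$. Let $\mathfrak b\subseteq S$ be an ideal with $\mathfrak b^r\subseteq\mathfrak m^{jr+1}S$ for some $r\ge1$. Then there is an $R$-linear map $\phi:S\to R$ with $\phi(1)=1$ and $\phi(\mathfrak b)\subseteq\mathfrak m^{j+1}$.*

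*Proof.* Consider the graded ring $A=R[t^{-1},\mathfrak mt^r]$. For $i\ge0$, its degree $i$ part is $A_i=\mathfrak m^{\lceil i/r\rceil}t^i$. The element $t^{-1}$ is a nonzerodivisor, and both $A/t^{-1}A\cong\operatorname{gr}_{\mathfrak m}R$ and $A[t]=R[t,t^{-1}]$ are regular. Hence $A$ is regular.

Let $A'\subseteq S[t,t^{-1}]$ be the $A$-algebra generated by $S$ and $\mathfrak bt^{jr+1}$. For $b\in\mathfrak b$ we have
$$(bt^{jr+1})^r\in(\mathfrak mt^r)^{jr+1}S,$$
so $A'$ is module-finite over $A$. By the direct summand theorem there is an $A$-linear map $\psi:A'\to A$ with $\psi(1)=1$.

For $s\in S$, let $\phi(s)$ be the degree zero part of $\psi(s)$. If $b\in\mathfrak b$, then $\psi(b)=t^{-(jr+1)}\psi(bt^{jr+1})$. Therefore
$$\phi(b)\in t^{-(jr+1)}A_{jr+1}=\mathfrak m^{j+1}.\qquad∎$$

*Proof of Theorem 2.1 in residue characteristic $p$.* Put $J=J_{k_1}\cdots J_{k_n}$. Choose $w\in R^+$ with $w^N=f$. Then $w\in\mathfrak m^+$, and $w$ is integral over $\mathfrak aR^+[1/c]$. So $w^{h+k_i}\in L_{k_i}\cap\mathfrak m^+$ for each $i$. By Proposition 3.2,
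$$f=w^j\prod_{i=1}^nw^{h+k_i}\in J\cdot w^j\mathfrak n.$$
In particular $f\in JB\cap R=J$. Since $JB\cong J\otimes_RB$, the element $f\otimes1$ is zero in $J\otimes_RC$, where
$$C=B/(w^j\mathfrak n+\mathfrak m^{j+1}B)=R^+/(w^j\mathfrak m^++\mathfrak m^{j+1}R^+).$$
The second equality holds because $p^{j+1}\in\mathfrak m^{j+1}$.

Tensor products commute with direct limits. So there is a local ring $(S,\mathfrak m_S)$, finite over $R$, with $R[w]\subseteq S\subseteq R^+$ and
$$f\otimes1=0\quad\text{in}\quad J\otimes_RS/(w^j\mathfrak m_S+\mathfrak m^{j+1}S).\tag{3.2}$$
Choose a positive multiple $r$ of $N$ with $\mathfrak m_S^r\subseteq\mathfrak mS$. Since $f\in\mathfrak m^N$, we have $w^{jr}=f^{jr/N}\in\mathfrak m^{jr}$. Hence $(w^j\mathfrak m_S)^r\subseteq\mathfrak m^{jr+1}S$.

Lemma 3.3 gives an $R$-linear map
$$S/(w^j\mathfrak m_S+\mathfrak m^{j+1}S)\longrightarrow R/\mathfrak m^{j+1},\qquad 1\mapsto1.$$
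Applying it to (3.2) shows that $f$ is zero in $J\otimes_RR/\mathfrak m^{j+1}=J/\mathfrak m^{j+1}J$. ∎

## 4. Proof of Theorem 2.1 in equal characteristic zero

Suppose $\mathbb Q\subseteq R$. We reduce to mixed characteristic. The homomorphism $\mathbb Z\to R$ is regular, so by Popescu's theorem [P], $R$ is a filtered direct limit of smooth $\mathbb Z$-algebras.

Fix generators of $\mathfrak a$ and generators $y_1,\dots,y_d$ of $\mathfrak m$. The conditions $f\in(y_1,\dots,y_d)^N$ and $cf\in\overline{\mathfrak a^N}$ are witnessed by two equations in finitely many elements of $R$. So there is a smooth $\mathbb Z$-algebra $A$, with a map $A\to R$, to which these elements and equations lift. We keep the same names for the lifts.

Let $\mathfrak p\subseteq A$ be the preimage of $\mathfrak m$. Then $f\in\mathfrak p^N$ and $\mathfrak p\cap\mathbb Z=0$. After inverting an element outside $\mathfrak p$, we may assume that $A/\mathfrak p$ is also smooth over $\mathbb Z$. Put
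$$J=\prod_{i=1}^n(\mathfrak a^{k_i+1}:_Ac^\infty)\subseteq A.$$
This ideal maps into $J_{k_1}\cdots J_{k_n}\subseteq R$, and $A\to R$ factors through $A_{\mathfrak p}$. It therefore suffices to prove that $f\in\mathfrak p^{j+1}JA_{\mathfrak p}$.

Let $M=(J+Af)/\mathfrak p^{j+1}J$, and let $M'\subseteq M$ be the submodule generated by $f$. We must show $M'_{\mathfrak p}=0$.

The module $M/M'$ has finitely many associated primes. So all but finitely many prime numbers are nonzerodivisors on it. Also, all but finitely many prime numbers are nonunits in $A/\mathfrak p$, since a smooth morphism is open. Choose a prime number $p$ with both properties, and let $\mathfrak P$ be a minimal prime of $\mathfrak p+pA$. As $A/(\mathfrak p+pA)$ is reduced, $\mathfrak PA_{\mathfrak P}=(\mathfrak p,p)A_{\mathfrak P}$.

The ring $A_{\mathfrak P}$ is regular local of residue characteristic $p$. By Section 3,
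$$f\in(\mathfrak p,p)^{j+1}JA_{\mathfrak P}\subseteq(\mathfrak p^{j+1}J+pJ)A_{\mathfrak P}.$$
Thus $M'_{\mathfrak P}\subseteq pM_{\mathfrak P}$. Since $p$ is a nonzerodivisor on $M/M'$, it follows that $M'_{\mathfrak P}=pM'_{\mathfrak P}$. Nakayama's lemma gives $M'_{\mathfrak P}=0$, and hence $M'_{\mathfrak p}=0$.

This completes the proof of Theorem 2.1, and of Theorem A. ∎

## 5. Proof of Theorem B

Fix an integer $e\ge m_0+h$ and put $d=e(e-2)$. Let $\mu_r\subseteq\mathbb C$ denote the group of $r$-th roots of unity. Use coordinates $y_0,\dots,y_{h-1},z$ on $\mathbb C^{h+1}$. For $\eta\in(\mu_{e^2})^{h-1}$, let $C_\eta$ be the smooth curve
$$y_0=t,\qquad y_i=\eta_it\quad(1\le i\le h-1),\qquad z=t^d\sum_{i=1}^{h-1}\eta_i^{-e}.$$
Let $I_0\subseteq\mathbb C[y,z]$ be the ideal of the union of these curves, and let $I$ be its localization at the origin. It is radical of pure height $h$.

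**Upper bound.** For $\omega\in\mu_e$, let $q_\omega$ be the polynomial of degree at most $e-2$ with $q_\omega(\zeta)=\zeta^{-1}$ for all $\zeta\in\mu_e\setminus\{\omega\}$. Then
$$F_\omega=z-y_0^d\sum_{i=1}^{h-1}q_\omega(y_i^e/y_0^e)$$
is a polynomial of order one at the origin. It vanishes on $C_\eta$ whenever $\omega\notin\{\eta_1^e,\dots,\eta_{h-1}^e\}$.

So among any $m+h-1$ of the $F_\omega$, at least $m$ vanish on any given curve $C_\eta$. Their product lies in $I^{(m)}$. Hence $\operatorname{ord}I^{(m)}\le m+h-1$ for $m\le m_0$.

**Lower bound for $m=1$.** Suppose that some $g\in I_0$ contains a monomial $y^\beta z^r$ with $|\beta|+r<h$.

The ideal $I_0$ is homogeneous for the weights $\deg y_i=1$ and $\deg z=d$. It is also stable under multiplying any one $y_i$ by an element of $\mu_e$. So we may assume that $g$ is weighted homogeneous and that the $y$-exponents of all its monomials are congruent to $\beta$ modulo $e$. Every entry of $\beta$ is less than $e$. Thus, up to a nonzero scalar,
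$$g=y^\beta\Big(z^r+\sum_{l=1}^rG_l(y_0^e,\dots,y_{h-1}^e)\,z^{r-l}\Big),$$
where $G_l$ is a form of degree $l(e-2)$.

Put $\theta=X_1^{e-1}+\dots+X_{h-1}^{e-1}$. Evaluating $g$ at the points $t=1$ of the curves shows that
$$\Psi=\theta^r+\sum_{l=1}^rG_l(1,X_1,\dots,X_{h-1})\,\theta^{r-l}$$
vanishes on $(\mu_e)^{h-1}$.

The top degree part of $\Psi$ is $\theta^r$. Since $r\le h-1$, it contains the monomial $(X_1\cdots X_r)^{e-1}$ with coefficient $r!$. Now reduce $\Psi$ using the relations $X_i^e=1$. This lowers the degree of every monomial it changes, so that coefficient is unchanged. We obtain a nonzero polynomial, of degree less than $e$ in each variable, that vanishes on $(\mu_e)^{h-1}$. This is impossible. Hence $\operatorname{ord}I\ge h$.

**Lower bound for all $m$.** Partial derivatives map $I^{(m)}$ into $I^{(m-1)}$. In characteristic zero, every nonzero element of $\mathfrak m$ has a partial derivative of order exactly one less. By induction, $\operatorname{ord}I^{(m)}\ge m+h-1$.

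For the last assertion of the theorem, take $m_0\ge\max\{N,k_1+1,\dots,k_n+1\}$. Comparing orders on both sides of the containment gives
$$N+h-1\ge j+1+\sum_{i=1}^n(k_i+h).\qquad∎$$

## 6. Proof of Theorem C

Put $X=\operatorname{Spec}R$ and $Z=\operatorname{Spec}R/I$, and let $0\ne f\in I$. Let $\pi_0:Y_0\to X$ be a log resolution of $I$ that is an isomorphism outside $Z$. Put $E_0=\pi_0^{-1}(Z)_{\rm red}$.

We use Grothendieck duality, Grauert–Riemenschneider vanishing, local vanishing for multiplier ideals [L, Theorem 9.4.1], and the following two results.

* If $Z$ is Du Bois, then $\mathcal O_Z\to \mathbf R\pi_{0*}\mathcal O_{E_0}$ is a quasi-isomorphism (Schwede [S07]).
* If $Z$ has rational singularities and $g:V\to Z$ is proper and surjective, then $\mathcal O_Z\to \mathbf Rg_*\mathcal O_V$ has a left inverse in the derived category (Kovács [K]; see also [B12, Theorem 2.12]).

Choose $\rho:Y\to Y_0$ so that $\pi=\pi_0\rho$ is a log resolution of both $I$ and $f$. We may assume that, for each minimal prime $P$ of $I$, the $P$-adic valuation $\operatorname{ord}_P$ is given by a prime divisor $F_P$ on $Y$. The coefficient of $F_P$ in $K_{Y/X}$ is $\operatorname{ht}P-1$.

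Let $D=\operatorname{div}_Y(f)$. For a reduced effective divisor $E\le D$, define the ideal
$$A_E=\Gamma\big(Y,\mathcal O_Y(K_{Y/X}-D+E)\big)\subseteq R.$$
For every minimal prime $P$ of $I$,
$$\operatorname{ord}_P(A_E)\ge\operatorname{ord}_P(f)-(h-1)-\operatorname{coeff}_{F_P}(E).\tag{6.1}$$

**Lemma 6.1.** *Suppose that $R^i\pi_*\mathcal O_Y(K_Y+E)=0$ for $i>0$. Suppose also that the composite*
$$\mathbf R\pi_*\mathcal O_Y(-E)\to \mathbf R\pi_*\mathcal O_Y=\mathcal O_X\to\mathcal O_Z$$
*is zero in the derived category. Then $f\in IA_E$.*

*Proof.* Put $M=\Gamma(Y,\mathcal O_Y(K_{Y/X}+E))$. Then $R\subseteq M$ and $A_E=fM$. By the vanishing hypothesis and duality,
$$M^\vee:=\mathbf R\!\operatorname{Hom}_R(M,R)\simeq \mathbf R\Gamma(Y,\mathcal O_Y(-E)).$$
The natural map $M^\vee\to R$ is dual to the inclusion $R\subseteq M$. Since $R$ is regular, $M$ is a perfect complex, so
$$\operatorname{Hom}_{D(R)}(M^\vee,R/I)=H^0(M\otimes^{\mathbf L}_RR/I)=M/IM.$$
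Under this identification, the composite in the statement is the class of $1$. Hence $1\in IM$. Multiplying by $f$ gives $f\in IA_E$. ∎

*Proof of Theorem C(1).* Let $0\neq f\in I^{(m+h)}$ and take $E=D_{\rm red}$. For small rational $\epsilon>0$ we have $D-E=\lfloor(1-\epsilon)D\rfloor$. Since $D$ is principal, local vanishing gives the first hypothesis of Lemma 6.1.

Put $E_1=\pi^{-1}(Z)_{\rm red}$, so that $E_1\le E$. The multiplier ideal of $(1-\epsilon)E_0$ on $Y_0$ is trivial. Local vanishing and the projection formula give
$$\mathbf R\rho_*\mathcal O_Y(K_Y+E_1)=\mathcal O_{Y_0}(K_{Y_0}+E_0).$$
By duality, $\mathbf R\rho_*\mathcal O_Y(-E_1)=\mathcal O_{Y_0}(-E_0)$. So the composite in Lemma 6.1 factors through
$$\mathbf R\pi_{0*}\mathcal O_{Y_0}(-E_0)\to\mathcal O_X\to\mathcal O_Z\simeq \mathbf R\pi_{0*}\mathcal O_{E_0},$$
which is zero. Therefore $f\in IA_E$. By (6.1), $A_E\subseteq I^{(m)}$. The containment in $I^n$ follows by induction on $n$. ∎

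*Proof of Theorem C(2).* The statement is local on $X$, and $Z$ is normal. So we may assume that $I=P$ is prime. If $P$ has height one, it is locally principal and the claim is clear. Assume $\operatorname{ht}P\ge2$, and let $0\neq f\in P^{(m+h-1)}$.

Choose an irreducible component $H$ of $\{f=0\}$ containing $Z$, and let $E$ be its strict transform. Then $E$ is smooth. The exact sequence
$$0\to\omega_Y\to\omega_Y(E)\to\omega_E\to0$$
and Grauert–Riemenschneider vanishing give the first hypothesis of Lemma 6.1.

Put $V=(E\cap\pi^{-1}(Z))_{\rm red}$. Since $E\to H$ is surjective, the map $g:V\to Z$ is proper and surjective. The map $\mathcal O_X\to \mathbf Rg_*\mathcal O_V$ factors through $\mathbf R\pi_*\mathcal O_E$. Hence the composite
$$\mathbf R\pi_*\mathcal O_Y(-E)\to\mathcal O_Z\to \mathbf Rg_*\mathcal O_V$$
is zero. The second arrow has a left inverse, so the first arrow is zero.

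Lemma 6.1 gives $f\in PA_E$. Since $E\ne F_P$, inequality (6.1) gives $A_E\subseteq P^{(m)}$. The remaining assertions follow by induction on $n$. ∎
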